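# Geometric models: a Chow–Rashevskii theorem and the exact support of renormalised models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which admissible models on the regularity structure of a subcritical singular SPDE arise from renormalisation. Call a model *geometric* if it satisfies every multilinear identity that holds for canonical lifts of smooth noises. We prove that the limits of renormalised canonical lifts are exactly the translates of geometric models by the renormalisation group. The support of the BPHZ model is one translate of the set of geometric models, and this set is parametrised by an explicit linear space. The noise need not be self-similar or Gaussian, provided it has a nondegenerate Gaussian part. For $\Phi^4_3$ and for multiplicative stochastic heat equations, the support is the whole space of admissible models.

## 1. Introduction

Bailleul and Hoshino [BH] parametrised admissible models by a product of Hölder spaces, and Bailleul and Bruned [BB] computed the action of renormalisation on the parameters. We ask which points of this space renormalisation actually produces.

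For rough paths the answer is classical. By the Chow–Rashevskii theorem, limits of lifts of smooth paths are described by the shuffle identities [FV]. These limits form the support of the Brownian rough path [LQZ].

**Previous results.** Support theorems were proved for the generalised parabolic Anderson model by Chouk and Friz [CF], and for Wick powers in two dimensions by Tsatsoulis and Weber [TW] and Matsuda [M]. The best general result is that of Hairer and Schönbauer [HSc]. They treat Gaussian noises that are white or approximately self-similar, under further technical assumptions. They show that the support is the closure of the smooth lifts renormalised by a coset of a subgroup of the renormalisation group. This does not say which models belong to that closure.

**New results.**

- We describe the closure by equations, which play the role of the shuffle identities.
- We parametrise it by an explicit linear space.
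- We prove the support theorem without self-similarity, for every noise with a nondegenerate Gaussian part and every convergent choice of counterterms.
- We give a necessary and sufficient condition for full support and verify it in two basic cases. This yields a Hörmander-type theorem on path space.

We work with periodic models and homogeneous kernels. In particular, logarithmic kernels are not covered.

**Method.** Following [CF, HSc], we create counterterms by perturbing the noise at high frequency. The difficulty is that a perturbation aimed at trees with $n$ noises normally makes smaller trees diverge. We avoid this by changing the *law* of some high-frequency coefficients of the noise, keeping their first $n-1$ moments and altering the $n$-th. The estimate behind this is in the spirit of Lindeberg's replacement method [MOO]. We then show by duality that every direction not reached in this way is forbidden by an identity.

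## 2. Setting and results

### Trees and models

Fix an integer scaling $s$ on $\mathbb R^D$, with dilations $\delta_\lambda$ and $|s|=\sum s_i$. Distances, balls $B(x,r)$ and $B_r=B(0,r)$, lengths $|k|$ of multi-indices, function spaces and Littlewood–Paley blocks $(\Delta_j)_{j\ge0}$ all refer to this scaling. "Periodic" refers to a fixed lattice $\prod_i\ell_i\mathbb Z$ with positive integers $\ell_i$. The quotient is $\mathbb T$.

There are finitely many noise types $l$, with exponents $\alpha_l<0$. There are finitely many kernels $G_t$, smooth away from $0$ and homogeneous of degree $\beta_t-|s|$, with $\beta_t>0$. Let $K_t$ be the usual truncation, so that $G_t-K_t$ is smooth [H, Lemma 5.5]. Fix a complete normal subcritical rule [BHZ] in which noises are neither differentiated nor multiplied together.

A *shape* $\tau$ is a tree conforming to the rule, with root $\rho$ and no polynomial decoration. Each vertex carries at most one noise. Each edge $e$ carries a kernel $G_e=\partial^kG_t$ of order $\beta_e=\beta_t-|k|$. Put
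$$\deg\tau=\sum\alpha_l+\sum\beta_e .$$
A shape is *pruned* if every vertex meeting at most one edge carries a noise. Fix a finite set $\mathcal S$ of shapes that contains the pruned shapes with $\deg\le0$ and is closed under taking subtrees and erasing noises.

We identify a decorated tree $\sigma=(\tau,m)$ with the monomial $y^m$ in the vertex positions $y=(y_w)$, and set $\deg\sigma=\deg\tau+|m|$. Functions of the vertex positions are identified with their averages over automorphisms. If $\tau$ is pruned and $m_\rho=0$, let $\tilde\sigma$ be the combination of trees corresponding to
$$(y-y_\rho)^m:=\prod_w(y_w-y_\rho)^{m_w}.$$
Let $\mathcal T_n$ be the set of such $\sigma$ with $n$ noises and $\deg\sigma\le0$.

Let $T$ be a finite-dimensional truncation of the reduced regularity structure of [BHZ], with the convention $\mathcal I(X^k)=0$. We take it stable under recentring, renormalisation and passage to subtrees. It contains the decorations of shapes in $\mathcal S$, and their planted versions, up to a large degree. A tree with $n$ noises has homogeneity $|\sigma|=\deg\sigma-n\kappa$. Here $\kappa>0$ is so small that no non-polynomial tree has integer homogeneity, for this or any smaller positive value.

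Let $\mathcal M$ be the Polish space of periodic admissible models that are limits of admissible models for smaller values of $\kappa$. Let $\mathcal M_n$ be the same space for the trees with at most $n$ noises, with distance $d_n$ and restriction map $\pi_n$. Write $\mathrm{Can}(\xi)$ for the canonical lift of a smooth periodic $\xi$.

An element $g$ of the renormalisation group $\mathfrak G$ is a family of constants $g(\sigma)$, $\sigma\in\bigcup_{n\ge2}\mathcal T_n$. The group acts jointly continuously on each $\mathcal M_n$ ([H, Theorem 8.44], [BHZ, §6]). We write this as a left action.

A periodic random distribution $\xi=(\xi_l)$ is *nondegenerate* if it is the sum of two independent random distributions, one of which is Gaussian with Cameron–Martin space containing $\bigoplus_lH^{\alpha_l+|s|/2}(\mathbb T)$. White noise is the case $\alpha_l=-|s|/2$.

A *scheme* consists of a nondegenerate $\xi$, mollifiers $\varrho_k\to\delta$ and deterministic $g_k\in\mathfrak G$ such that $g_k\mathrm{Can}(\varrho_k*\xi)$ converges in probability for every small $\kappa$. We denote its limit by $\mathbf Z$. We assume:

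- **(A1)** Every pruned $\tau\in\mathcal S$ with at least two noises has $\deg\tau>-|s|/2$.
- **(A2)** At least one scheme exists.

(A1) is the usual condition excluding variance blow-up. (A2) is the conclusion of the BPHZ theorem [CH, HSt].

### Geometric models

A *forest* $F$ is a disjoint union of pruned shapes from $\mathcal S$. An *observable of order $n$* is a finite sum $L=\sum_F(F,\Theta_F)$, where each $F$ has $n$ noises and $\Theta_F$ is a smooth compactly supported function of the vertex positions. Its value on a smooth noise is
$$L(\xi)=\sum_F\int\Theta_F(y)\prod_{e=(w,w')}G_e(y_w-y_{w'})\prod_{w\text{ noisy}}\xi_{l(w)}(y_w)\,dy,$$
where $w$ is the parent of $w'$. Lemma 4 below extends $L$ to a continuous function $L(Z)$ on $\mathcal M_n$.

**Definition.** An *identity* is an observable with $L(\xi)=0$ for all smooth periodic $\xi$. A model $Z$ is *geometric* if $L(Z)=0$ for every identity $L$.

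Write $\mathcal G\subset\mathcal M$ for the geometric models, and $\mathcal G_n\subset\mathcal M_n$ for the models satisfying the identities of order at most $n$. These sets are closed.

For $D=1$ and the Heaviside kernel, $\mathbf 1_{t<t'}+\mathbf 1_{t'<t}=1$ gives the first shuffle identity. For the heat kernel, localising $(\partial_t-\Delta)u^2=2u\xi-2|\nabla u|^2$, with $u=G*\xi$, gives an identity.

### The parameter spaces

Let $\mathcal B_n$ be the closure of the smooth functions in $\prod_{\sigma\in\mathcal T_n}\mathcal C^{|\sigma|}(\mathbb T)$. Lemma 5, a variant of the parametrisation in [BH], gives a homeomorphism
$$\mathcal M_n\to\mathcal M_{n-1}\times\mathcal B_n,\qquad Z\mapsto(\pi_{n-1}Z,[Z]_n).$$

Fix $r_0>|s|+\max|\alpha_l|$. Let $\Psi$ be the space of $\psi=(\psi_l)$ in $C_c^\infty(B_1)$ whose moments of order $|k|\le r_0$ vanish. Let $\chi\in C_c^\infty(B_4)$ equal $1$ on $B_2$. We also write $\chi$ for $\prod_w\chi(y_w)$.

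For $n\ge2$, let $P_n$ be the span of the $X^k\tilde\sigma$ with $\sigma\in\mathcal T_n$ and $\deg\sigma+|k|\le0$, graded by $\deg$. For $p\in P_n$ and $\psi\in\Psi$ set
$$\Lambda_\psi(p)=\lim_{j\to\infty}\big(p\cdot\chi\circ\delta_{2^{-j}}\big)(\psi).$$
This is the integral over $\mathbb R^D$ of the canonical lift of $\psi$ with untruncated kernels. The limit exists by Lemma 7.

Let $W_n\subset P_n^*$ be the span of the $\Lambda_\psi$. Let $V_n\subset\mathcal B_n$ be the closed span of the vectors $D_wf$, for $w\in W_n$ and $f\in C^\infty(\mathbb T)$, where
$$(D_wf)_\sigma=\sum_{|k|\le-\deg\sigma}\frac{w(X^k\tilde\sigma)}{k!}(-\partial)^kf .$$
Set $V_1=\mathcal B_1$.

### Results

**Theorem 1.** Assume (A1) and (A2), and let $\mathfrak H=\{g\in\mathfrak G:g\mathcal G=\mathcal G\}$.

1. The set $\mathcal G$ is the closure of $\{h\,\mathrm{Can}(\xi):h\in\mathfrak H,\ \xi\text{ smooth}\}$. The closure of $\{g\,\mathrm{Can}(\xi):g\in\mathfrak G,\ \xi\text{ smooth}\}$ is the disjoint union of the sets $a\mathcal G$, $a\in\mathfrak G/\mathfrak H$.
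2. For every scheme there is $a\in\mathfrak G$ with $\operatorname{supp}\mathbf Z=a\mathcal G$. This is also the set of all limits of sequences $g_k\mathrm{Can}(\xi_k)$ with arbitrary smooth $\xi_k$.
3. There are maps $\Phi_n:\mathcal G_{n-1}\to\mathcal B_n/V_n$, Lipschitz on bounded sets, such that
$$\mathcal G_n=\{Z:\ \pi_{n-1}Z\in\mathcal G_{n-1},\ [Z]_n\in\Phi_n(\pi_{n-1}Z)\}.$$
Consequently $\mathcal G$ is homeomorphic to $\prod_nV_n$.
4. Let $T'\subset T$ be the substructure given by a normal subrule. Suppose that for each $n\ge2$ the functions $\psi\mapsto\Lambda_\psi(\tilde\sigma)$, $\sigma\in\mathcal T_n\cap T'$, are linearly independent. Then, for every scheme, the restriction of $\mathbf Z$ to $T'$ has full support in $\mathcal M(T')$. For $T'=T$ the condition is also necessary.

**Theorem 2.** The independence condition holds for the usual structure $T'$, without differentiated kernels, of each of the following equations:

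- (a) $\partial_tu=\Delta u+\sum_lA_l(u)\xi_l$, in any space dimension $d\ge1$, for all $\alpha_l\in(-2,0)$ satisfying (A1);
- (b) the $\Phi^4_3$ equation.

Thus, under (A2), every model in $\mathcal M(T')$ is a limit of renormalised canonical lifts and lies in the support of $\mathbf Z$.

For $d\ge2$, case (a) is the full subcritical range. The statement fails for $d=0$, where the shuffle identities hold.

For vector fields $A_l$ on $\mathbb R^m$, define elementary differentials by $A_\tau=D^kA_l(A_{\tau_1},\dots,A_{\tau_k})$ when $\tau=\Xi_l\prod_{i\le k}\mathcal I(\tau_i)$.

**Corollary 3.** Let $u$ be the renormalised solution, for any scheme, of
$$\partial_tu=\partial_x^2u+\sum_lA_l(u)\xi_l\quad\text{on }[0,1]\times S^1 .$$
Here the $\xi_l$ are independent space-time white noises, $A_l\in C_b^\infty(\mathbb R^m,\mathbb R^m)$, and $u_0$ is smooth. Suppose the $A_\tau$ with at most four vertices span $\mathbb R^m$ at every point. Then the support of $u$ in the uniform topology consists of all continuous functions with initial value $u_0$.

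For example, one noise with $A(u)=(1,\cos u_1,\sin u_1)$ gives full support to a system with three components.

## 3. Observables of a model

For a forest with components $\tau_i$, put $\omega(F)=\sum_i(\deg\tau_i+|s|)$. Write $\Theta_{x,\lambda}(y)=\Theta(\delta_{1/\lambda}(y-x))$, where all vertices are translated by $x$.

**Lemma 4.** Each observable of order $n$ defines a function on $\mathcal M_n$. There is $q$ such that, for $\Theta$ supported in a fixed ball and $\lambda\le1$,
$$|(F,\Theta_{x,\lambda})(Z)|\lesssim\lambda^{\omega(F)-n\kappa}\|\Theta\|_{C^q},\tag{1}$$
uniformly in $x$ and on bounded sets of models. The difference of the values at $Z$ and $Z'$ obeys the same bound with an extra factor $d_n(Z,Z')$.

*Proof.* We use the reconstruction, multiplication and Schauder theorems for modelled distributions, with their Lipschitz versions [H, Theorems 3.10, 4.7, 5.12 and Proposition 4.10]. Let $\mathsf T$ denote the Taylor lift to a high order. Let $\mathcal K_e$ lift convolution with $G_e$: apply the integration operator for $K_t$, add $\mathsf T((G_t-K_t)*\mathcal Rf)$, and differentiate.

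Given test functions $\theta_w$, define recursively
$$f_\tau=\mathsf T\theta_\rho\cdot\Xi_l\cdot\prod_{e\text{ at }\rho}\mathcal K_ef_{\tau_e},\qquad u_\tau=\mathcal Rf_\tau .$$
Here $\tau_e$ is the tree above $e$, and $\Xi_l$ is omitted if the root has no noise. Each $f_\tau$ lies in some $\mathcal D^\gamma$ with $\gamma$ large. Set $(\tau,\bigotimes\theta_w)(Z)=\int u_\tau$, and multiply over the components of a forest.

Let the $\theta_w$ be bumps of height one and scale $\lambda$ in $B(x,\lambda)$. Say that $f\in\mathcal D^\gamma$ has *size* $\lambda^a$ if, for $y,z\in B(x,4\lambda)$,
$$\|f(y)\|_\zeta\lesssim\lambda^{a-\zeta},\qquad\|f(y)-\Gamma_{yz}f(z)\|_\zeta\lesssim\lambda^{a-\gamma}|y-z|^{\gamma-\zeta}.$$
Then $\mathsf T\theta_w$ has size $1$ and $\Xi_l$ has size $\lambda^{|\Xi_l|}$. Sizes multiply, by the multiplication theorem after rescaling.

Suppose $f$ has size $\lambda^a$ and is supported in $B(x,\lambda)$. Its global $\mathcal D^\gamma$ norm is then $O(\lambda^{a-\gamma})$. By reconstruction, $\mathcal Rf$ tested against a bump of height one and scale $\lambda$ is $O(\lambda^{a+|s|})$.

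We claim that $\mathcal K_ef$ has size $\lambda^{a+\beta_e}$. The Schauder theorem gives the increment bound. At a point at distance $2\lambda$ from $x$, $\mathcal K_ef$ is the Taylor jet of $G_e*\mathcal Rf$. Homogeneity of $G_e$ gives the pointwise bound there, and the increment bound propagates it to $B(x,4\lambda)$.

By induction $f_\tau$ has size $\lambda^{|\tau|}$, which gives (1) for tensor products. The same argument applies to differences of models and to bumps supported in $B(x,R\lambda)$. The kernel theorem extends the definition and the bounds to general $\Theta$. ∎

The *symbol* of an observable of order $n$ is the family of smooth periodic functions, indexed by $\sigma\in\mathcal T_n$,
$$(\operatorname{sym}L)_\sigma(x)=\sum_{\ell\in\text{lattice}}\ \sum_{m:(\tau,m)\cong\sigma}\frac{\partial^m\Theta_\tau}{m!}(x+\ell,\dots,x+\ell).$$
Disconnected forests do not contribute to it.

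**Lemma 5.** There is a continuous action $(Z,v)\mapsto Z+v$ of $\mathcal B_n$ on $\mathcal M_n$ and a map $[\,\cdot\,]_n:\mathcal M_n\to\mathcal B_n$ with the following properties.

- (a) The map $(\pi_{n-1},[\,\cdot\,]_n)$ is a bijection onto $\mathcal M_{n-1}\times\mathcal B_n$. It and its inverse are Lipschitz on bounded sets. It turns the action into translation of the second factor.
- (b) For $L$ of order $n$, $L(Z+v)=L(Z)+\langle v,\operatorname{sym}L\rangle$.
- (c) If $g\in\mathfrak G$ equals $b$ on $\mathcal T_n$ and vanishes elsewhere, then $gZ=Z+b$ on $\mathcal M_n$.

*Proof.* Consider pruned shapes with $n$ noises. The elements $X^k\tilde\sigma$ form a basis of their decorations. Every branch at the root has fewer than $n$ noises. Hence $\Gamma_{yx}\tilde\sigma$ is determined by $\pi_{n-1}Z$. Moreover
$$h_x(y):=\Gamma_{yx}\tilde\sigma-\tilde\sigma$$
involves only trees with fewer than $n$ noises, since $(y-y_\rho)^m$ is translation invariant. Once the $\Pi_x\tilde\sigma$ are given, admissibility and the extension theorem [H, Theorem 5.14] determine the rest of the model, in a way that is Lipschitz on bounded sets.

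For two models with the same $\pi_{n-1}$, the difference $v_\sigma=\Pi'_x\tilde\sigma-\Pi_x\tilde\sigma$ is therefore independent of $x$. It lies in $\mathcal C^{|\sigma|}$ if $|\sigma|<0$, and vanishes if $|\sigma|>0$. Conversely, adding any such $v$ gives a model. This defines the action. In (c), the renormalisation map fixes trees with fewer noises and sends $\tilde\sigma$ to $\tilde\sigma+b_\sigma\mathbf 1$, which proves (c).

Next we extend a model from level $n-1$ to level $n$. We have $h_x\in\mathcal D^{|\sigma|}$ and $h_x(x)=0$. Set $\Pi_x\tilde\sigma=\mathcal Rh_x$. For $|\sigma|<0$ use the wavelet reconstruction operator from the proof of [H, Theorem 3.10]. It is linear, commutes with lattice translations, and sends $y\mapsto\Gamma_{yz}a$ to $\Pi_za$. These properties give periodicity and the algebraic relations, and the reconstruction bound gives the analytic ones. We obtain a section $\mathsf s$ of $\pi_{n-1}$ that is Lipschitz on bounded sets.

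For (b), take $\Theta=\bigotimes\theta_w$ on a pruned shape $\tau$ with $n$ noises. The modelled distribution $f_\tau$ is the same for $Z$ and $Z+v$. Its component with $n$ noises is the Taylor expansion of $\Theta$ on the diagonal. Thus $(\Pi'_x-\Pi_x)f_\tau(x)$ agrees near $x$, up to an error of positive order, with
$$\sum_mv_{(\tau,m)}(y)\,\frac{\partial^m\Theta}{m!}(y,\dots,y).$$
Uniqueness of reconstruction proves (b) for connected forests. Disconnected forests depend only on $\pi_{n-1}Z$.

Finally, let $\chi_0\in C_c^\infty(B_{1/4})$ equal $1$ near $0$. For $\sigma=(\tau,m)\in\mathcal T_n$, define periodic distributions
$$Y_j^\sigma(Z)(\varphi)=\Big(\tau,\ \varphi(y_\rho)(y-y_\rho)^m\prod_w\chi_0\big(\delta_{2^j}(y_w-y_\rho)\big)\Big)(Z),$$
and set
$$([Z]_n)_\sigma=\sum_{j\ge0}\Delta_jY_j^\sigma(Z).\tag{2}$$
By (1), $\|\Delta_jY_j^\sigma\|_\infty\lesssim2^{-j|\sigma|}$, with the corresponding Lipschitz bound. By (b), $[Z+v]_n=[Z]_n+v$. So the inverse map in (a) is $(Y,v)\mapsto\mathsf s(Y)+(v-[\mathsf s(Y)]_n)$. All these constructions are independent of small $\kappa$, so they respect the closures defining $\mathcal M_n$ and $\mathcal B_n$. ∎

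An expression on an unpruned forest can be *pruned* by successively integrating out noiseless vertices that meet at most one edge. This preserves its values on smooth noises and keeps the test function smooth.

For smooth periodic $h$, define $L_h$ as follows. Erase the noise at one vertex $w$, multiply the test function by $h_{l(w)}(y_w)$, prune, and sum over $w$.

**Lemma 6.** For $g\in\mathfrak G$ and $L$ of order $n$, the map $\xi\mapsto L(g\,\mathrm{Can}(\xi))$ is a continuous polynomial on smooth noises, of degree at most $n$. Its part of degree $n$ is $L(\xi)$, and $L(\mathrm{Can}(\xi))=L(\xi)$. Its derivative in direction $h$ is $L_h(g\,\mathrm{Can}(\xi))$.

*Proof.* We use Bruned's recursive formula [Br, §§3–4]. It states that $\Pi_x=\Pi_x^\circ R_g$, where $\Pi_x^\circ$ is multiplicative and $R_g$ contracts one subtree at the root. Written out, it reads
$$\Pi_x(\tau,k)=\sum_{A,m}\frac{g(A,m)}{m!}\prod_{w\in A}\partial^{m_w}\big((\cdot-x)^{k_w}\,U^A_{w,x}\big).\tag{3}$$
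Here $A$ runs over subtrees containing the root, possibly with noises erased. The bare root has weight $1$ and $m=0$. Otherwise $g(A,m)=0$ unless $(A,m)\in\bigcup_{n\ge2}\mathcal T_n$. The function $U^A_{w,x}$ is the product of $\Pi_x$ applied to each planted branch or noise at $w$ that is not in $A$.

For smooth models, $u_\tau(x)=(\Pi_xf_\tau(x))(x)$. Insert (3) and group the terms according to $A$. Each vertex $w\in A$ contributes the Taylor polynomial of $\theta_w$. Each edge $e$ leaving $A$ contributes $\Pi_x(\mathcal K_ef_{\tau_e})(x)$, which agrees with $G_e*u_{\tau_e}$ to high order at $x$. Terms lost by truncation also vanish to high order at $x$. Hence
$$u_\tau=\sum_{A,m}\frac{g(A,m)}{m!}\prod_{w\in A}\partial^{m_w}(\theta_wU_w^A).\tag{4}$$
Now $U^A_w$ is the product of the $G_e*u_{\tau_e}$ over edges leaving $A$ at $w$, times $\xi_l$ if the noise at $w$ is not in $A$.

Every nontrivial $A$ absorbs at least two noises, which gives the statements on degrees. Use (4) to define $u_\tau$ for unpruned shapes too. Differentiating in $\xi$ replaces one unabsorbed noise by $h$. This gives exactly (4) for the tree with that noise erased and with $\theta_w$ multiplied by $h_l$. Pruning does not change $\int u_\tau$, because every nontrivial $A$ that contributes is pruned and has $m_\rho=0$. ∎

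In particular, $L_h$ is an identity whenever $L$ is.

## 4. Construction of identities

Fix $n\ge2$. For $\psi\in\Psi$ put $(\psi_{\varepsilon,z})_l(y)=\varepsilon^{\alpha_l}\psi_l(\delta_{1/\varepsilon}(y-z))$ and $\psi_\varepsilon=\psi_{\varepsilon,0}$. A change of variables gives
$$(F,\Theta_{x,\lambda})(\psi_{\varepsilon,z})=\lambda^{\omega(F)}(F,\Theta)(\psi_{\varepsilon/\lambda,z'}),\qquad z'=\delta_{1/\lambda}(z-x).\tag{5}$$
For $\gamma\le0$, let $\operatorname{jet}^\gamma_zL\in P_n$ be the part of degree $\gamma$ of the Taylor expansion at $(z,\dots,z)$ of the connected part of $L$. Let $N_n\subset P_n$ be the annihilator of $W_n$.

The next lemma is a power-counting statement of Weinberg type. It is where (A1) is used.

**Lemma 7.** The limits $\Lambda_\psi(p)$ exist, and $W_n$ and $N_n$ are graded. Moreover:

- (a) There is $\nu>0$ such that, for $\psi\in\Psi$ and dyadic $\varepsilon\le1$,
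$$L(\psi_{\varepsilon,z})=\sum_{\gamma\le0}\varepsilon^{|s|+\gamma}\Lambda_\psi(\operatorname{jet}^\gamma_zL)+O(\varepsilon^{|s|+\nu}).$$
This is uniform in $z$ and over bounded sets of test functions.
- (b) For each $p\in N_n$ there is an observable $L_p$ that vanishes on all smooth noises, periodic or not, and whose connected part equals $p$ near the origin.

*Proof.* Write $L\equiv L'$ if the two observables agree on $\Psi$. Let $\mathcal E$ be the Fréchet space of observables of order $n$ supported where all vertices are in $\overline B_4$, and satisfying
$$\partial^k\Theta_F(0)=0\quad\text{whenever }\omega(F)+|k|\le|s|.$$

*Step 1: a normal form.* We construct a continuous linear map $E$ into $\mathcal E$ such that
$$L\equiv\chi\sum_{\gamma\le0}\operatorname{jet}^\gamma_0L+E(L).\tag{6}$$

Split $\Theta_F=\chi\Theta_F+(1-\chi)\Theta_F$. In the second term we may cut off the noisy vertices to $B_{3/2}$. On the resulting support some vertex lies outside $B_2$, while every component has a vertex in $B_{3/2}$. So some edge has distinct endpoints.

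Use a fixed partition of unity to select such an edge. Absorb its kernel, which is smooth there, into the test function, delete the edge, and prune. Both sides of the edge contain a noise, so the number of components increases by one. Repeat on the new terms. The process stops, and leaves only test functions of the form $\chi\Theta$.

From each $\Theta$ remove the Taylor monomials $y^k$ with $\omega(F)+|k|\le|s|$. For connected $F$ these give the first term of (6). For disconnected $F$, the value $(F,\chi y^k)(\psi)$ is a product over components, and some component has $\deg\tau_i+|s|+|k_i|\le|s|/2$. By (A1) that component is a single noise. Its factor is then a vanishing moment of $\psi$. This proves (6).

*Step 2: iteration over scales.* On $\mathcal E$ define
$$\mathsf S(F,\Theta)=2^{-\omega(F)}E(F,\Theta\circ\delta_{1/2}).$$
By (5), $(\mathsf S^jL)(\psi)=L(\psi_{2^{-j}})$. We have $\mathsf S=\mathsf D+\mathsf N$, where $\mathsf N$ strictly increases the number of components and
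$$\mathsf D^j(F,\Theta)=2^{-j\omega(F)}(F,\chi\cdot\Theta\circ\delta_{2^{-j}}),\qquad j\ge1.$$
Let $2\nu$ be the least positive value of $\omega(F)+|k|-|s|$. By Taylor's formula, the operators $2^{j(|s|+2\nu)}\mathsf D^j$ are equicontinuous on $\mathcal E$. A nonzero word in $\mathsf D$ and $\mathsf N$ has fewer than $n$ letters $\mathsf N$, so there are $O(j^n)$ such words of length $j$. Hence the operators $2^{j(|s|+\nu)}\mathsf S^j$ are equicontinuous. In particular $L(\psi_\varepsilon)=O(\varepsilon^{|s|+\nu})$ for $L\in\mathcal E$.

*Step 3: polynomials.* Let $p\in P_n$ have degree $\gamma\le0$, and put
$$a_j=(p\cdot\chi\circ\delta_{2^{-j}})(\psi)=2^{j(|s|+\gamma)}(\chi p)(\psi_{2^{-j}}).$$
By Step 1, $p\cdot\chi\circ\delta_{1/2}\equiv\chi p+E_p$, where $E_p\in\mathcal E$ involves only disconnected forests. Thus
$$a_{j+1}-a_j=2^{j(|s|+\gamma)}(\mathsf S^jE_p)(\psi).$$
The series $C_p=\sum_{j\ge0}2^{j(|s|+\gamma)}\mathsf S^jE_p$ converges in $\mathcal E$ and involves only disconnected forests. Therefore
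$$\Lambda_\psi(p)=(\chi p+C_p)(\psi),\qquad a_j-\Lambda_\psi(p)=O(2^{-j(\nu-\gamma)}).$$
With (6) and translation, this proves (a). It also gives $\Lambda_{\psi_{1/2}}(p)=2^{-|s|-\gamma}\Lambda_\psi(p)$, so $W_n$ and $N_n$ are graded.

*Step 4: removing the restrictions on $\psi$.* If $p\in N_n$, then $\chi p+C_p$ vanishes on $\Psi$. Choose $\eta_k\in C_c^\infty(B_1)$ dual to the monomials $y^k$, $|k|\le r_0$. For any smooth $\xi$,
$$Q\xi=\chi_0\xi-\sum_k\Big(\int y^k\chi_0\xi\Big)\eta_k\in\Psi .$$
Expand $(\chi p+C_p)(Q\xi)=0$ multilinearly and prune. This is an observable $L_p$ evaluated at $\xi$. Any term containing an $\eta_k$ has an isolated noisy vertex, so it is disconnected. This proves (b). ∎

**Proposition 8.** For $Z,Z'\in\mathcal G_n$,
$$\operatorname{dist}\big([Z]_n-[Z']_n,V_n\big)\le C\,d_{n-1}(\pi_{n-1}Z,\pi_{n-1}Z'),$$
where $C$ depends only on a bound for $\pi_{n-1}Z$ and $\pi_{n-1}Z'$.

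*Proof.* Let $\varphi=(\varphi_\sigma)$ annihilate $V_n$ and have frequencies $\lesssim\lambda^{-1}$, with $\lambda\le1$. We first build an identity with symbol $\varphi$. Put
$$J_z\varphi=\sum_{\deg\sigma+|k|\le0}\frac{\partial^k\varphi_\sigma(z)}{k!}X^k\tilde\sigma\in P_n .$$
Since $\langle D_wf,\varphi\rangle=\int f(z)\,w(J_z\varphi)\,dz$, we have $J_z\varphi\in N_n$ for every $z$. Write $J_z\varphi=\sum_b\varphi^b(z)p_b$ in a homogeneous basis of $N_n$, with $\deg p_b=\gamma_b$.

Let $\Theta_{b,F}$ be the test functions of $L_{p_b}$. Let $\eta\in C_c^\infty$ have lattice translates summing to $1$. Define
$$\Theta_F(z,y)=\eta(z)\sum_b\varphi^b(z)\,\lambda^{|s|+\gamma_b-\omega(F)}\,\Theta_{b,F}\big(\delta_{1/\lambda}(y-z)\big).$$
By scaling, for each fixed $z$ these test functions give an observable that vanishes on all smooth noises.

Let $\bar y$ be the barycentre of the $n$ noisy vertices, and let $L$ have test functions $\Theta_F(\bar y,y)$. Then $L$ is an identity. Indeed, apply Fourier inversion in $z$. Multiplying the test functions by $e^{i\zeta\cdot\bar y}$ amounts to replacing $\xi(y)$ by $e^{i\zeta\cdot y/n}\xi(y)$, so each Fourier mode contributes zero.

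Near the diagonal, the connected part of $L$ is $\eta(\bar y)(J_{\bar y}\varphi)(y-\bar y)$. It differs from $\eta(\bar y)\sum_\sigma\varphi_\sigma(y_\rho)(y-y_\rho)^m$ by a Taylor remainder with zero symbol. Hence $\operatorname{sym}L=\varphi$.

Decompose $L$ by a partition of unity in $\bar y$ at scale $\lambda$, and apply Lemma 4 to each piece. Summing the local $C^q$ norms by the Sobolev and Bernstein inequalities gives, for $Y,Y'$ in a bounded subset of $\mathcal M_n$,
$$|L(Y)-L(Y')|\lesssim d_n(Y,Y')\sum_b\lambda^{\gamma_b-n\kappa}\|\varphi^b\|_{L^1}\lesssim d_n(Y,Y')\sum_\sigma\lambda^{|\sigma|}\|\varphi_\sigma\|_{L^1}.$$
The last step uses that $\varphi^b$ is a combination of the $\partial^k\varphi_\sigma$ with $\deg\sigma+|k|=\gamma_b$.

Take $Y=Z-[Z]_n$ and $Y'=Z'-[Z']_n$. Since $L(Z)=L(Z')=0$, Lemma 5 gives
$$|\langle[Z]_n-[Z']_n,\varphi\rangle|\lesssim d_{n-1}(\pi_{n-1}Z,\pi_{n-1}Z')\sum_\sigma\lambda^{|\sigma|}\|\varphi_\sigma\|_{L^1}.\tag{7}$$

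Now let $\phi\in\mathcal B_n^*$ annihilate $V_n$. The space $V_n$ is translation invariant, so each $\Delta_j\phi$ annihilates it too. By Besov duality,
$$\sum_{j,\sigma}2^{-j|\sigma|}\|\Delta_j\phi_\sigma\|_{L^1}\lesssim\|\phi\|.$$
Apply (7) to $\Delta_j\phi$ with $\lambda=2^{-j}$, sum over $j$, and use the Hahn–Banach theorem. ∎

## 5. Changing one moment of the noise

We use two standard facts about a finite sum of Wiener chaoses [J, Chapters 5–6]. All $L^q$ norms on it are equivalent. Also, tightness and convergence in probability imply boundedness and convergence in $L^2$, respectively.

**Proposition 9.** For every scheme and every $n$, the set $S_n=\operatorname{supp}\pi_n\mathbf Z$ satisfies $S_n+V_n=S_n$.

*Proof.* Pass to a subsequence along which the scheme converges almost surely for $\kappa/2$, and condition on the non-Gaussian part of the noise. We may then assume that $\xi$ is Gaussian, possibly not centred, and that $\pi_n\mathbf Z(\xi)\in S_n$ almost surely. For $n=1$ the claim follows from the Cameron–Martin theorem.

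Let $n\ge2$. Take $f\in C^\infty(\mathbb T)$ and $w=\sum_at_a\Lambda_{\psi^a}\in W_n$ homogeneous, so that $w$ vanishes outside one degree $\gamma\le0$. It suffices to show that $\pi_n\mathbf Z+D_wf\in S_n$ almost surely.

*Step 1: the perturbation.* Fix a large integer $J$. Consider indices $\iota=(a,\varepsilon,z)$, where $\varepsilon\in\{2^{-J},\dots,2^{-2J+1}\}$ is dyadic and $z\in\delta_\varepsilon\mathbb Z^D$ is taken modulo the lattice. Let $e_\iota$ be the periodisation of $\psi^a_{\varepsilon,z}$, and put
$$c_\iota=J^{-1}t_a\,\varepsilon^{-\gamma}f(z)=O(1/J).$$

The $e_\iota$ are smooth atoms with vanishing moments, normalised in $\bigoplus_lH^{\alpha_l+|s|/2}$. By the usual almost-orthogonality estimate, $\|\sum x_\iota e_\iota\|\lesssim\|x\|_{\ell^2}$ in that space, uniformly in $J$. The same then holds in the Cameron–Martin norm. After multiplying the $\psi^a$ by a small constant and adjusting the $t_a$, their Gram matrix $\mathsf A$ in the Cameron–Martin space satisfies $\mathsf A\le\mathrm{Id}$.

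Add to the Wiener integrals of the $e_\iota$ an independent Gaussian vector with covariance $\mathrm{Id}-\mathsf A$. This gives independent standard Gaussians $\zeta_\iota$ such that
$$\xi=\xi'+\sum_\iota\zeta_\iota e_\iota,\qquad\xi'\text{ independent of }(\zeta_\iota).$$

Let $H_k$ be the monic Hermite polynomials. Choose a bounded function $\vartheta$ with $\mathbb E[\vartheta(\zeta)H_k(\zeta)]=\mathbf 1_{k=n}$ for $0\le k\le n$. For large $J$, let $\hat\zeta_\iota$ have density $1+c_\iota\vartheta$ with respect to the standard Gaussian law. Then
$$\mathbb EH_k(\hat\zeta_\iota)=0\quad(1\le k<n),\qquad\mathbb EH_n(\hat\zeta_\iota)=c_\iota .$$
Couple the variables so that $\mathbb P(\hat\zeta_\iota\ne\zeta_\iota)=O(1/J)$, with the pairs independent of each other and of $\xi'$. Put $\hat\xi=\xi'+\sum\hat\zeta_\iota e_\iota$. Its law is absolutely continuous with respect to that of $\xi$. So $\hat{\mathbf Z}=\mathbf Z(\hat\xi)$ is defined, and $\pi_n\hat{\mathbf Z}\in S_n$ almost surely.

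*Step 2: polynomials of the noise.* Let $Y(\xi)$ lie in the chaoses of order at most $n$. Expand it as
$$Y=\sum_\beta Y_\beta(\xi')H_\beta(\zeta),\qquad H_\beta(\zeta)=\prod_\iota H_{\beta_\iota}(\zeta_\iota),\qquad\sum_\iota\beta_\iota\le n .$$
The coefficient of $H_n(\zeta_\iota)$ is a constant, which we call $Y_\iota$. We claim that for $q\ge2$,
$$\Big\|Y(\hat\xi)-Y(\xi)-\sum_\iota c_\iota Y_\iota\Big\|_{L^q}\lesssim J^{-1/(2q)}\|Y\|_{L^2}.\tag{8}$$

The expression inside the norm is $\sum_{\beta\ne0}Y_\beta R_\beta$, where
$$R_\beta=H_\beta(\hat\zeta)-H_\beta(\zeta)-\mathbb EH_\beta(\hat\zeta).$$
By the moment conditions, $R_\beta$ has mean zero in each pair $(\zeta_\iota,\hat\zeta_\iota)$ with $\beta_\iota>0$, conditionally on the others. By the coupling and Hölder's inequality, $\|R_\beta\|_{L^q}\lesssim J^{-1/(2q)}$.

For martingale differences, Burkholder's inequality gives $\|\sum d_i\|_{L^q}^2\lesssim\sum\|d_i\|_{L^q}^2$. Order the indices, and apply this after grouping by the largest index in the support of $\beta$, then by the next largest, and so on. After at most $n$ steps,
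$$\Big\|\sum Y_\beta R_\beta\Big\|_{L^q}^2\lesssim\sum\|Y_\beta\|_{L^q}^2\|R_\beta\|_{L^q}^2\lesssim J^{-1/q}\|Y\|_{L^2}^2 .$$
This is (8).

*Step 3: fluctuations of the model.* By Lemma 6 and passage to the limit, (8) applies to $Y=L(\mathbf Z)$ for any observable of order at most $n$. We have $Y_\iota=L(e_\iota)$ if the order is $n$, and $Y_\iota=0$ if it is smaller.

For $\sigma\in\mathcal T_n$ put $\mu_j^\sigma=\sum_\iota c_\iota Y_j^\sigma(\mathrm{Can}(e_\iota))$. For $\sigma$ with fewer noises put $\mu_j^\sigma=0$.

Since $\mathbf Z$ is a model for $\kappa/2$, Lemma 4 shows that the variables $2^{j(|\sigma|+\kappa/2)}\Delta_jY_j^\sigma(\mathbf Z)(x)$ are tight, hence bounded in $L^2$. Then (8) and Bernstein's inequality give
$$\mathbb E\big\|\Delta_j\big(Y_j^\sigma(\hat{\mathbf Z})-Y_j^\sigma(\mathbf Z)-\mu_j^\sigma\big)\big\|_\infty\lesssim J^{-1/(2q)}\,2^{-j(|\sigma|+\kappa/2-|s|/q)}.\tag{9}$$
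For $q>2|s|/\kappa$, the sum of these errors tends to zero in $\mathcal C^{|\sigma|}$ in probability as $J\to\infty$.

*Step 4: the mean.* Let $\sigma\in\mathcal T_n$. The cutoff in $Y_j^\sigma$ prevents different lattice translates of one bump from interacting. So $\mu_j^\sigma$ is a sum over unperiodised bumps with $z\in\delta_\varepsilon\mathbb Z^D$.

Put $\lambda=2^{-j}$ and test against an $L^1$-normalised bump at scale $\lambda$. Fix one scale $\varepsilon$ and omit its weight $1/J$.

- If $\varepsilon\le\lambda$, there are $O((\lambda/\varepsilon)^{|s|})$ relevant points $z$. By (5) and Lemma 7(a), after summing over $a$, each contributes $O\big(\varepsilon^{-\gamma}\lambda^{\deg\sigma}(\varepsilon/\lambda)^{|s|+\gamma}\big)$. The total is $O(\lambda^{\deg\sigma-\gamma})$.
- If $\varepsilon>\lambda$, there are $O(1)$ relevant points. The functions $\psi^a_{\varepsilon/\lambda,z'}$ are bounded in every $C^q$, since $\alpha_l<0$. By (5), the total is $O(\lambda^{\deg\sigma})$.

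Since $\gamma\le0$, it follows that $\|\Delta_j\mu_j^\sigma\|_\infty\lesssim2^{-j(|\sigma|+n\kappa)}$, uniformly in $J$.

Now fix $j$ and a test function $\varphi$. By Lemma 7(a), scale $\varepsilon$ contributes to $\mu_j^\sigma(\varphi)$, before weighting,
$$\sum_z\varepsilon^{|s|}f(z)\sum_k\frac{\partial^k\varphi(z)}{k!}\,w(X^k\tilde\sigma)+O(\varepsilon^{\nu-\gamma}).$$
This Riemann sum converges to $\langle(D_wf)_\sigma,\varphi\rangle$. Each block has finitely many Fourier modes, so $\Delta_j\mu_j^\sigma\to\Delta_j(D_wf)_\sigma$ uniformly as $J\to\infty$. With the uniform bound, $\sum_j\Delta_j\mu_j^\sigma\to(D_wf)_\sigma$ in $\mathcal C^{|\sigma|}$.

Combine this with (2) and (9). In the coordinates $([\,\cdot\,]_1,\dots,[\,\cdot\,]_n)$, the difference between $\pi_n\hat{\mathbf Z}$ and $\pi_n\mathbf Z$ tends to $(0,\dots,0,D_wf)$ in probability. As $S_n$ is closed, $\pi_n\mathbf Z+D_wf\in S_n$ almost surely. ∎

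## 6. Proof of Theorem 1

Let $\mathfrak H_n$ be the set of $g$ such that $\pi_n(g\,\mathrm{Can}(\xi))\in\mathcal G_n$ for all smooth $\xi$. We prove two statements by induction.

- **(I$_n$)** If $\xi_k$ are smooth random noises, $g_k\in\mathfrak G$, and $g_k\mathrm{Can}(\xi_k)$ converges in probability, then there is a convergent sequence $a_k\in\mathfrak G$ with $a_k^{-1}g_k\in\mathfrak H_n$.
- **(II$_n$)** Every scheme with all $g_k\in\mathfrak H_n$ has $\operatorname{supp}\pi_n\mathbf Z=\mathcal G_n$.

Together they imply a third.

- **(III$_n$)** Let $\Phi:\mathcal G_n\to\mathbb R$ be continuous. If $\Phi(\pi_ng\,\mathrm{Can}(\xi))$ is independent of $\xi$ for each $g\in\mathfrak H_n$, then $\Phi$ is constant.

Indeed, (A2) and (I$_n$) give a scheme with $g_k\in\mathfrak H_n$. Then $\Phi(\pi_n\mathbf Z)$ is a limit in probability of constants. So $\Phi$ is constant on the support, which is $\mathcal G_n$.

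For $n=1$ we have $\mathcal G_1=\mathcal M_1$ and $\mathfrak H_1=\mathfrak G$, and (II$_1$) follows from Proposition 9. Assume the statements for $n-1$.

**Proof of (I$_n$).** Let $L$ be an identity of order $n$ and let $g\in\mathfrak H_{n-1}$. Each $L_h$ is an identity of order $n-1$. By Lemma 6,
$$c_g(L):=L(g\,\mathrm{Can}(\xi))\quad\text{is independent of }\xi.\tag{10}$$

If $\operatorname{sym}L=0$, then $L$ is a continuous function of $\pi_{n-1}Z$ by Lemma 5. By (III$_{n-1}$) it is constant on $\mathcal G_{n-1}$, and it vanishes at $\mathrm{Can}(0)$. Thus
$$\operatorname{sym}L=0\ \text{ and }\ \pi_{n-1}Z\in\mathcal G_{n-1}\quad\Longrightarrow\quad L(Z)=0.\tag{11}$$

So $c_g(L)$ depends only on $\operatorname{sym}L$. The model $g\,\mathrm{Can}(0)$ is translation invariant, so averaging $L$ over translations does not change $c_g(L)$. Hence $c_g(L)$ depends only on $\int\operatorname{sym}L$.

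These integrals form a subspace $E_n\subset\mathbb R^{\mathcal T_n}$ as $L$ ranges over identities. There is therefore a unique $b(g)\in E_n$ with
$$c_g(L)=b(g)\cdot\int\operatorname{sym}L .$$
Let $a(g)\in\mathfrak G$ equal $b(g)$ on $\mathcal T_n$ and vanish elsewhere. By Lemma 5(b) and (c), $a(g)^{-1}g\in\mathfrak H_n$.

Given a sequence as in (I$_n$), we may assume $g_k\in\mathfrak H_{n-1}$ by (I$_{n-1}$). The constants $c_{g_k}(L)=L(g_k\mathrm{Can}(\xi_k))$ converge for every identity $L$ of order $n$. So $a(g_k)$ converges, which proves (I$_n$).

**Proof of (II$_n$).** Clearly $S_n\subset\mathcal G_n$. Let $Y\in\mathcal G_n$. By (II$_{n-1}$) there are $Z^i\in S_n$ with $\pi_{n-1}Z^i\to\pi_{n-1}Y$. By Proposition 8 there are $v^i\in V_n$ with $[Z^i]_n+v^i\to[Y]_n$. Then $Z^i+v^i\to Y$ by Lemma 5, and $Z^i+v^i\in S_n$ by Proposition 9. So $Y\in S_n$.

This completes the induction. Let $N$ be the largest number of noises in a tree of $T$. Identities of order greater than $N$ have zero symbol, so (11) gives $\mathcal G=\mathcal G_N$.

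**Cosets.** We claim that $g\mathcal G\cap\mathcal G\ne\emptyset$ implies $g\mathcal G=\mathcal G$. Suppose inductively that the models in $g\mathcal G$ satisfy all identities of order less than $n$. Then $gh\in\mathfrak H_{n-1}$ for every $h\in\mathfrak H_N$. For an identity $L$ of order $n$, (10) and (III$_N$) show that $Y\mapsto L(gY)$ is constant on $\mathcal G$. It vanishes at one point by hypothesis, so it vanishes everywhere.

Hence $g\mathcal G\subset\mathcal G$. The same argument for $g^{-1}$ gives equality. In particular $\mathfrak H_N=\mathfrak H$, and different cosets give disjoint sets $a\mathcal G$.

**Parts 1 and 2.** Given a scheme, take $a_k\to a$ from (I$_N$). Then $a_k^{-1}g_k\in\mathfrak H$ defines a scheme with limit $a^{-1}\mathbf Z$. Its support is $\mathcal G$ by (II$_N$). So $\operatorname{supp}\mathbf Z=a\mathcal G$, and the lifts $h\,\mathrm{Can}(\xi)$, $h\in\mathfrak H$, are dense in $\mathcal G$.

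Every point of the support is a limit of realisations of $g_k\mathrm{Can}(\varrho_k*\xi)$. Conversely, $g_k\mathrm{Can}(\xi_k)\in a_k\mathcal G$ for all smooth $\xi_k$, so every limit of such a sequence lies in $a\mathcal G$. Finally, (I$_N$) for deterministic sequences shows that every limit of renormalised canonical lifts lies in some $a\mathcal G$.

**Part 3.** By Proposition 8, the map $\pi_{n-1}Z\mapsto[Z]_n+V_n$ is well defined on $\pi_{n-1}\mathcal G_n$ and Lipschitz on bounded sets. Its domain is dense in $\mathcal G_{n-1}$, by (II$_{n-1}$) applied to a scheme with $g_k\in\mathfrak H$. So it extends to a map $\Phi_n$ on $\mathcal G_{n-1}$. The set $\mathcal G_n$ is closed, and it is $V_n$-invariant by Proposition 9 and (II$_n$). This gives the stated description.

By the Bartle–Graves theorem, the quotient map $\mathcal B_n\to\mathcal B_n/V_n$ has a continuous right inverse. Hence $\mathcal G_n\cong\mathcal G_{n-1}\times V_n$.

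**Part 4.** Let $\sigma\in\mathcal T_n\cap T'$. By independence and the grading, there is $w\in W_n$ of degree $\deg\sigma$ with $w(\tilde\sigma')=\mathbf 1_{\sigma'=\sigma}$ for all $\sigma'\in\mathcal T_n\cap T'$. Among the coordinates in $T'$, the vector $D_wf$ equals $f$ at $\sigma$, and is otherwise nonzero only in smaller degrees. By induction on the degree, $V_n$ projects densely onto the coordinates in $T'$.

The coordinates (2) are compatible with restriction to $T'$. So by Proposition 9, the support of the restricted model at level $n$ is invariant under all translations of its last coordinate. Full support follows by induction on $n$.

Conversely, a nontrivial relation $\sum\varphi_\sigma\Lambda_\psi(\tilde\sigma)=0$, valid for all $\psi$, gives a nonzero constant $\varphi$ annihilating $V_n$. Then $\mathcal G\ne\mathcal M$ by part 3, so $a\mathcal G\ne\mathcal M$. ∎

## 7. The examples

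Here $G$ is the heat kernel. Since $W_n$ is graded, independence can be checked one degree at a time.

**Proof of Theorem 2(a).** A shape in $T'$ has degree
$$\sum_{w\text{ noisy}}(\alpha_{l(w)}+2)+2\,\#\{\text{noiseless vertices}\}-2 .$$
So every vertex of a tree in $\mathcal T_n\cap T'$ carries a noise.

Suppose there is a nontrivial relation. Polarise it and fix the types of the $n$ noises. We obtain a kernel
$$B(y_1,\dots,y_n)=\sum_\tau p_\tau(y)\prod_{(w,w')\in\tau}G(y_w-y_{w'}),$$
summed over rooted trees on $\{1,\dots,n\}$, with polynomials $p_\tau$ not all zero. This kernel annihilates products of test functions in $B_1$ with vanishing moments. Write $y_i=(t_i,x_i)$, and let $\partial_i$ differentiate in the first coordinate of $x_i$. Then $\prod_i\partial_i^{\,r}B=0$ on $B_1^n$ for large $r$.

Choose distinct small times, compatible with some $\tau$, such that $p_\tau(t,\cdot)\ne0$. As a function of $x$, $B$ is then a nontrivial sum of terms $q_\tau e^{-Q_\tau}$, where $q_\tau$ is a polynomial and
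$$Q_\tau(x)=\sum_{(w,w')\in\tau}\frac{|x_w-x_{w'}|^2}{4(t_w-t_{w'})}.$$
The mixed terms of $Q_\tau$ determine the edges of $\tau$, and the times determine their orientation. So the $Q_\tau$ are distinct. Since $\partial_iQ_\tau\ne0$, each $\partial_i$ sends $qe^{-Q_\tau}$ with $q\ne0$ to a nonzero function of the same form. Such analytic functions are linearly independent for distinct $Q_\tau$. This is a contradiction. ∎

**Proof of Theorem 2(b).** Write $Y=\mathcal I(\Xi)$, so that $\deg Y=-\frac12$. Take $\psi=(\partial_t-\Delta)u$ with $u\in\Psi$. Then $G*\psi=u$ and $G*(x_i\psi)-x_iu=2\,\partial_iG*u$. The trees in $\bigcup_{n\ge2}\mathcal T_n\cap T'$ are the following.

| $\sigma$ | $\deg\sigma$ | $\Lambda_\psi(\tilde\sigma)$ |
|---|---|---|
| $Y^n$, $n=2,3$ | $-n/2$ | $\int u^n$ |
| $Y^{n-1}\mathcal I(X_i\Xi)$, $n=2,3$, $1\le i\le3$ | $1-n/2$ | $2\int u^{n-1}\,\partial_iG*u$ |
| $Y\,\mathcal I(Y^3)$ | $0$ | $\int u\,G*u^3$ |
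| $Y^2\mathcal I(Y^2)$ | $0$ | $\int u^2\,G*u^2$ |
| $Y^2\mathcal I(Y^3)$ | $-1/2$ | $\int u^2\,G*u^3$ |

The integrals $\int u^n$ are nonzero for a tall thin positive bump whose moments have been corrected.

Every other functional has the form $\int u^a\,K*u^b$. Take $u=u_1+u_2$, with $u_1$ supported later in time than $u_2$. By causality the only mixed term is $\int u_1^a\,K*u_2^b$. So different pairs $(a,b)$ cannot cancel.

It remains to see that this mixed term is not identically zero when $K=G$, or $K=c\cdot\nabla G$ with $c\ne0$. Concentrate $u_1$ and $u_2$ at two points. After normalisation, their squares and cubes can be made to converge to Dirac masses, and the functions themselves to high spatial derivatives of Dirac masses. The limit is a spatial derivative of $K$ at the difference of the two points. This is not identically zero at positive times. ∎

**Proof of Corollary 3.** Periodise the noise in time with a large period, which does not affect the solution on $[0,1]$. Here $\alpha_l=-3/2$. Condition (A1) holds, and (A2) holds by the BPHZ theorem. An undecorated tree with $n$ vertices, all noisy, has degree $n/2-2$. So it belongs to $\mathcal T_n$ exactly when $n\le4$.

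Let $\bar u$ be smooth with $\bar u(0)=u_0$. Let $\mathrm{Aut}(\tau)$ denote the automorphism group of $\tau$. By the spanning assumption there are smooth periodic $v_\tau$ such that, on $[0,1]\times S^1$,
$$(\partial_t-\partial_x^2)\bar u=\sum_\tau\frac{v_\tau}{\#\mathrm{Aut}(\tau)}A_\tau(\bar u).\tag{12}$$
Set $v_\sigma=0$ for all other pruned trees with undecorated root. Define a smooth admissible model $Z^v$ on $T'$ inductively by
$$\Pi_x\tilde\sigma(y)=\big(\Pi_yh_x(y)\big)(y)+v_\sigma(y),$$
with $h_x$ as in Lemma 5. For positive degrees this is the reconstruction of $h_x$. For negative degrees the analytic bound is immediate. Thus $Z^v\in\mathcal M(T')$, and $(\Pi_x\sigma)(x)=v_\sigma(x)$.

Let $U$ solve the abstract equation for $Z^v$. The coefficient of an undecorated tree $\tau$ in $\sum_lA_l(U)\Xi_l$ is $A_\tau(\mathcal RU)/\#\mathrm{Aut}(\tau)$, by Taylor expansion in the fixed point equation. For a smooth model, reconstruction is evaluation on the diagonal. Hence $\mathcal RU$ solves (12), and so equals $\bar u$.

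The solution map is continuous at $Z^v$ ([H, §7], [HP]). By Theorem 2(a), $Z^v$ lies in the support of $\mathbf Z$ restricted to $T'$. So $\bar u$ lies in the support of $u$. Such functions $\bar u$ are dense among the continuous functions with initial value $u_0$. ∎

## References

[BB] I. Bailleul, Y. Bruned, *Parametrization of renormalized models for singular stochastic PDEs*, arXiv preprint (2021).

[BH] I. Bailleul, M. Hoshino, *Paracontrolled calculus and regularity structures I*, J. Math. Soc. Japan 73 (2021).

[Br] Y. Bruned, *Recursive formulae in regularity structures*, Stoch. PDE Anal. Comput. 6 (2018).

[BHZ] Y. Bruned, M. Hairer, L. Zambotti, *Algebraic renormalisation of regularity structures*, Invent. Math. 215 (2019).

[CF] K. Chouk, P. Friz, *Support theorem for a singular SPDE: the case of gPAM*, Ann. Inst. H. Poincaré Probab. Statist. 54 (2018).

[CH] A. Chandra, M. Hairer, *An analytic BPHZ theorem for regularity structures*, arXiv:1612.08138.

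[FV] P. Friz, N. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press (2010).

[H] M. Hairer, *A theory of regularity structures*, Invent. Math. 198 (2014).

[HP] M. Hairer, É. Pardoux, *A Wong–Zakai theorem for stochastic PDEs*, J. Math. Soc. Japan 67 (2015).

[HSc] M. Hairer, P. Schönbauer, *The support of singular stochastic partial differential equations*, Forum Math. Pi 10 (2022), e1.

[HSt] M. Hairer, R. Steele, *The BPHZ theorem for regularity structures via the spectral gap inequality*, Arch. Ration. Mech. Anal. 248 (2024).

[J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press (1997).

[LQZ] M. Ledoux, Z. Qian, T. Zhang, *Large deviations and support theorem for diffusion processes via rough paths*, Stochastic Process. Appl. 102 (2002).

[M] T. Matsuda, *Characterization of the support for Wick powers of the additive stochastic heat equation*, arXiv:2001.11705.

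[MOO] E. Mossel, R. O'Donnell, K. Oleszkiewicz, *Noise stability of functions with low influences: invariance and optimality*, Ann. of Math. 171 (2010).

[TW] P. Tsatsoulis, H. Weber, *Spectral gap for the stochastic quantization equation on the 2-dimensional torus*, Ann. Inst. H. Poincaré Probab. Statist. 54 (2018).
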